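\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}
\newcommand\R{\mathbb R}\newcommand\Z{\mathbb Z}\newcommand\N{\mathbb N}
\newcommand\eps{\varepsilon}\newcommand\ox{\otimes}
\newcommand\Ham{\operatorname{Ham}}\newcommand\ord{\operatorname{ord}}
\newcommand\area{\operatorname{area}}\newcommand\id{\operatorname{id}}
\newcommand\pp{\mathbf p}\newcommand\cc{\mathbf c}\newcommand\PP{\mathcal P}

\title{Lagrangian Packing Obstructions and Non-displaceable Links\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a packing obstruction for Lagrangian tori in products of two-spheres. In every dimension $2n\geq6$ it provides:
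\begin{itemize}
\item A displaceable Lagrangian torus with packing number two.
\item A non-displaceable Lagrangian link whose components are displaceable.
\item A displaceable torus that is recurrent under every Hamiltonian diffeomorphism.
\end{itemize}
Such examples were known in dimensions two and four. In ours, all spheres but one have area of order at most $1/n$. We show that this order cannot be improved.
\end{abstract}

\tableofcontents

\section{Motivation and main results}

\subsection{Questions}

Three disjoint discs in a sphere cannot each occupy more than a third of its area. We are concerned with what remains of this observation in higher dimensions, where a Lagrangian submanifold encloses no volume.

Let $L$ be a closed Lagrangian submanifold of a closed symplectic manifold $(M,\omega)$. Its \emph{packing number} is the supremum of all $k$ for which there are $\phi_1,\dots,\phi_k\in\Ham(M,\omega)$ such that the sets $\phi_i(L)$ are pairwise disjoint. Thus $L$ is displaceable iff this number is at least two.

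\begin{question}[Packing]\label{q:pack}
If $\dim M\geq6$, can a displaceable Lagrangian torus have finite packing number?
\end{question}

Floer homology vanishes for a displaceable Lagrangian, and also for a disjoint union of such. It therefore gives no direct answer to this question or to the next one.

\begin{question}[Links]\label{q:link}
If $\dim M\geq6$, can a disjoint union of displaceable Lagrangian tori be non-displaceable?
\end{question}

We call $L$ \emph{recurrent} under $\phi$ iff $\phi^k(L)\cap L\neq\emptyset$ for infinitely many $k\in\N$. V.~Ginzburg and C.~Viterbo conjectured that this holds for all $L$ and all Hamiltonian $\phi$. F.~Bro\'ci\'c and E.~Shelukhin \cite{BS} found counterexamples in every symplectic manifold of dimension at least six. This leaves the following.

\begin{question}[Recurrence]\label{q:rec}
If $\dim M\geq6$, can a displaceable Lagrangian torus be recurrent under all Hamiltonian diffeomorphisms?
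\end{question}

In dimension four the three questions were answered affirmatively by C.~Y.~Mak and I.~Smith \cite{MS} and by L.~Polterovich and E.~Shelukhin \cite{PS}. To our knowledge they were open in all higher dimensions. We answer them affirmatively in each of these dimensions.

\subsection{The packing obstruction}

Let $m\geq1$, $n:=m+1$, $0<A<\frac12$, and $a>0$. Let $S_0$ be a round two-sphere of area $1$, and $S_1,\dots,S_m$ round two-spheres of area $2a$. Let $C_0\subset S_0$ be a horizontal circle that bounds a disc of area $A$. For $j\geq1$ let $C_j\subset S_j$ be the equator. We define
\[
M:=S_0\times\dots\times S_m,\qquad L:=C_0\times\dots\times C_m,
\]
and equip $M$ with the product form $\omega$. A half-turn of $S_0$ about a horizontal axis takes $L$ to a disjoint torus $L'$.

\begin{thm}[Three tori]\label{thm:main}
Assume that
\begin{equation}\label{eq:hyp}
(2m+1)a<3A-1,\qquad ma<1-2A.
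\end{equation}
Then for all $\phi_1,\phi_2,\phi_3\in\Ham(M,\omega)$ two of the tori $\phi_1(L),\phi_2(L),\phi_3(L)$ intersect. Hence $L$ has packing number two.
\end{thm}

For each $m$ and each $A\in(\frac13,\frac12)$, condition \eqref{eq:hyp} holds if $a$ is small. For $A=\frac25$ it reads $a<1/(10m+5)$. This answers Question \ref{q:pack}. The numbers $A$ and $a$ need not be rational.

\subsection{Non-displaceable links and recurrence}

The next two results answer Questions \ref{q:link} and \ref{q:rec}.

\begin{cor}[Non-displaceable link]\label{cor:link}
If \eqref{eq:hyp} holds then every Hamiltonian image of $L$ meets $L\cup L'$. In particular, $L\cup L'$ is non-displaceable, although $L$ and $L'$ are displaceable.
\end{cor}

\begin{cor}[Recurrence]\label{cor:rec}
If \eqref{eq:hyp} holds then for every $\phi\in\Ham(M,\omega)$ the set $\{k\in\N\,|\,\phi^k(L)\cap L\neq\emptyset\}$ has lower density at least $\frac12$.
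\end{cor}

The half-turn shows that the constant $\frac12$ is optimal.

\subsection{Displacement by means of many small factors}

Condition \eqref{eq:hyp} bounds the sum of the areas of the small spheres. A bound on each area that is independent of $m$ would not suffice.

\begin{thm}[Displaceable link]\label{thm:flex}
If $ma\geq10$ then $L\cup L'$ is displaceable. In particular, $L$ has packing number at least four.
\end{thm}

Thus for fixed $A\in(\frac13,\frac12)$ the passage from rigidity to flexibility takes place at values of $a$ of order $1/m$.

\subsection{Remarks, related work, organization}

\subsubsection*{Remarks}

\noindent\textbf{On the proof of Theorem \ref{thm:main}.}
Consider three disjoint discs in $S^2$. The sphere is their union with a pair of pants, whose area is positive. We prove an enumerative version of this decomposition. It expresses a count of spheres in $M$ as a sum of two kinds of terms: a pair of pants times three discs, and two annuli times two discs. Some of the spheres have area $1+2ma<3A$, which is too little for the first kind. The second kind is excluded by a differential equation for the count of annuli.

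\medskip\noindent\textbf{On the hypotheses.}
We do not claim that the constants in Theorems \ref{thm:main} and \ref{thm:flex} are optimal. For $m=1$ the conclusion of Corollary \ref{cor:link} holds whenever $a<3A-1$, by \cite{MS}. For $m=1$ and small $a$, the article \cite{PS} also bounds the packing number when $A\leq\frac13$. We do not treat that range.

\subsubsection*{Related work}

\noindent\textbf{Links and packing.}
Polterovich \cite[Example 6.3.C]{Po} showed that a pair of circles as above becomes displaceable after multiplication with the zero section of $T^*S^1$. Theorem \ref{thm:flex} is a variant of this phenomenon, in which many small factors replace one large factor. The four-dimensional obstructions in \cite{MS,PS} come from bulk-deformed Floer theory in symmetric product orbifolds. Spectral invariants of these orbifolds and their Weyl laws are studied in \cite{MSS}. Our proof uses neither orbifolds nor virtual techniques. Every symplectic manifold of dimension at least six contains tori with infinite packing number, by \cite{CS}; see the discussion in \cite{BS}.

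\medskip\noindent\textbf{Recurrence.}
Ginzburg and B.~G\"urel \cite{GG} proved recurrence under pseudo-rotations of projective spaces. The passage from a packing bound to recurrence is due to \cite{PS}.

\medskip\noindent\textbf{Techniques.}
The complex $K_i$ below is the Koszul model for the Floer complex of a toric fibre \cite{Cho,CO}. Moduli spaces of annuli underlie the Cardy relation \cite{Ab}. For toric fibres they are related to the Hessian of the potential in \cite{FOOO2}. Compensating for a shrinking boundary circle by an interior constraint, and organizing this in a mapping cone, are ideas from open Gromov--Witten theory \cite{Fu,ST}. Lemma \ref{le:rot} is a version for annuli of the familiar fact that on a torus, rotation of loops acts as a divergence operator.

\subsubsection*{Organization}

Section \ref{sec:back} introduces the curve counts and states their boundary formula. Section \ref{sec:proofs} derives the results stated above. The boundary formula and a computation for spheres are proved in Appendix \ref{sec:aux}.

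\section{Background and a boundary formula}\label{sec:back}

In this section, in Section \ref{subsec:main}, and in the appendix we assume that \eqref{eq:hyp} holds and that the tori $L_i:=\phi_i(L)$, $i=1,2,3$, are pairwise disjoint. We fix $\eps>0$ such that
\begin{equation}\label{eq:eps}
(2m+1)a+2\eps<3A-1,\qquad ma+\eps<1-2A.
\end{equation}
We put $\kappa:=A-a-\eps$. Since $3A-1<A$, we have $ma<\kappa$. The letters $i,k,l$ label the three tori, and $j\in\{0,\dots,m\}$ labels the factors.

\subsection{Weights}

We consider Laurent monomials in variables $z_i,q,t$, and $w_{ij}$ with $j\geq1$. Four additive functions on monomials are defined by the table
\[
\begin{array}{c|cccc}
&z_i&q&t&w_{ij}\\\hline
\area&A&1&a&0\\
\deg&1&2&1&0\\
\sigma&1&2&0&0\\
e&0&1&0&0
\end{array}
\]
Let $\Lambda$ be the ring of formal rational linear combinations of monomials that have only finitely many terms below each bound on the area. It is an integral domain. For $f\in\Lambda$ we denote by $\ord f$ the least area of a monomial in $f$, with $\ord0=\infty$. We denote by $\overline f$ the result of setting all $w_{ij}$ equal to $1$. We also define
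\[
\nabla_{i0}:=z_i\frac{\partial}{\partial z_i},\qquad
\nabla_{ij}:=w_{ij}\frac{\partial}{\partial w_{ij}}\quad(j\geq1).
\]
None of these operations decreases $\ord$.

Let $D_j^\pm\subset S_j$ be the two discs bounded by $C_j$, where $D_0^+$ has area $A$. We orient $C_j$ as $\partial D_j^+$ and fix a point $p_j\in C_j$. Let $u$ be a map from a compact oriented surface to $M$, with boundary on $L_1\cup L_2\cup L_3$. We write the class of its boundary in $H_1(L_i)$ as $\sum_j\gamma_{ij}\,\phi_{i*}[C_j]$. Then
\[
[u]=\sum_{i,j}\gamma_{ij}\,\phi_{i*}[D_j^+]+\sum_jn_j[S_j]
\]
for unique integers $n_j$. The \emph{weight} of $u$ is the monomial
\[
q^{n_0}\,t^{2(n_1+\dots+n_m)}\prod_i\Big(z_i^{\gamma_{i0}}\prod_{j\geq1}(tw_{ij})^{\gamma_{ij}}\Big).
\]
Its area is $\int u^*\omega$, and its degree is half the Maslov index of $u$. Weights multiply under gluing. The discs $\phi_i(D_j^\pm)$ have the weights
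\[
\lambda_{i0}^+=z_i,\qquad\lambda_{i0}^-=q/z_i,\qquad\lambda_{ij}^\pm=tw_{ij}^{\pm1}\quad(j\geq1).
\]
We call $f\in\Lambda$ \emph{effective} iff each of its monomials of area at most $1$ is a (possibly empty) product of these weights. We use the same word after setting $w_{ij}=1$. Such products satisfy
\begin{equation}\label{eq:eff}
0\leq e\leq\sigma.
\end{equation}
Finally, we put $W_{ij}:=\lambda_{ij}^+-\lambda_{ij}^-$ and $W_i:=W_{i0}$. Then $\ord W_i=A$, and for $j\geq1$,
\begin{equation}\label{eq:crit}
\overline{W_{ij}}=0,\qquad\overline{\nabla_{ij}W_{ij}}=2t,\qquad\overline{\nabla_{ij}^2W_{ij}}=0.
\end{equation}

\subsection{Complexes of constraints}

All complexes are free over $\Lambda$ and graded modulo two. Cells are graded by dimension, and tensor products carry Koszul signs. We fix $i$ and $j$ and write $p,c,D^\pm$ for $p_j,C_j,D_j^\pm$. We define three complexes.
\begin{itemize}
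\item $K_{ij}$ has the basis $p,c$, with $dp=W_{ij}c$ and $dc=0$.
\item $X_{ij}$ is the cellular complex of $S_j$. It has the basis $p,c,D^\pm$, with $dD^\pm=\pm c$. We write $S:=D^++D^-$.
\item $E_{ij}$ is spanned by the cells $p\ox p$, $c\ox p$, $p\ox c$, $\delta$, $\tau^\pm$ of $C_j\times C_j$. Here $\delta$ is the diagonal and $\tau^\pm$ are the two triangles, so that $c\ox c=\tau^++\tau^-$. The differential extends that of $K_{ij}\ox K_{ij}$ by $d\delta=0$ and $d\tau^\pm=\pm(\delta-c\ox p-p\ox c)$.
\end{itemize}
A direct computation shows that the formulas
\begin{align*}
o(p)&:=p+\lambda_{ij}^+D^++\lambda_{ij}^-D^-,&o(c)&:=c,\\
\Delta(p)&:=p\ox p+\lambda_{ij}^+\tau^++\lambda_{ij}^-\tau^-,&\Delta(c)&:=\delta
\end{align*}
define chain maps. Taking tensor products over $j$, we obtain complexes $K_i,X_i,E_i$ and chain maps $o:K_i\to X_i$ and $\Delta:K_i\to E_i$. By means of $\phi_i$ we view the basis elements of $K_i$, $X_i$, and $E_i$ as closed cells in $L_i$, $M$, and $L_i\times L_i$, respectively.

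For $I\subset\{0,\dots,m\}$ let $\alpha_I\in K_i$ be the basis element with $c$ in the factors $j\in I$ and $p$ in the others. We abbreviate $\pp:=\alpha_\emptyset$ and $\cc_j:=\alpha_{\{j\}}$. Then $d\pp=\sum_jW_{ij}\cc_j$.

Let $B_i:=\widehat K_i\oplus X_i$ be the mapping cone of $o$. Here $\widehat K_i$ is a copy of $K_i$ with reversed parity, and
\[
d\widehat\alpha:=o(\alpha)-\widehat{d\alpha}.
\]
The map $\pi_i:B_i\to K_i$ that sends $\widehat\alpha$ to $\alpha$ and $X_i$ to zero anticommutes with $d$.

\subsection{Perturbed curves}

Let $J^0$ be the product complex structure on $M$. We choose Hamiltonian isotopies $\phi_i^{s_i}$ from the identity to $\phi_i$, and define
\[
J^s:=(\phi_1^{s_1}\phi_2^{s_2}\phi_3^{s_3})_*J^0\quad(s\in[0,1]^3),\qquad J_i:=\phi_{i*}J^0.
\]
Let $\Sigma$ be a compact Riemann surface whose boundary circles carry labels in $\{1,2,3\}$. \emph{Data} on $\Sigma$ consist of a smooth map $s:\Sigma\to[0,1]^3$ and an inhomogeneous term $\nu$. The latter is a smooth family of antilinear maps $T_\zeta\Sigma\to(T_xM,J^{s(\zeta)})$. We write $J:=J^s$. We require that $(J,\nu)=(J_i,0)$ near a circle with label $i$, and that $\int_\Sigma\sup_M|\nu|^2<\eps$.

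A \emph{solution} is a map $u:\Sigma\to M$ that satisfies $\overline\partial_Ju=\nu$ and sends each circle with label $i$ to $L_i$. The index of this equation is $n\chi(\Sigma)+\mu(u)$, where $\mu$ is the Maslov index. Solutions satisfy
\begin{equation}\label{eq:energy}
0\leq\frac12\int_\Sigma|du|^2<\int_\Sigma u^*\omega+\eps.
\end{equation}
(See \cite[Theorem C.1.10 and Lemma 2.2.1]{McS}.) We use two families of domains.

\medskip\noindent\textbf{Annuli.}
Let $k\neq i$. For $0<r<\infty$ let $\Sigma_r:=[0,r]\times\R/\Z$, with label $k$ at $0$ and label $i$ at $r$. Its marked points are $(0,0)$ and $(r,0)$. Let $\Sigma_\infty$ be the disc $([0,\infty)\times\R/\Z)\cup\{\infty\}$, with marked points $(0,0)$ and $\infty$.

For each ordered pair $(k,i)$ we choose data on this family, with $\eps/2$ in place of $\eps$, such that $J$ is invariant under rotation of $\R/\Z$. On $\Sigma_\infty$ we require the data to equal $(J_i,0)$ near $\infty$. For large $r$ we take their restriction to $\Sigma_r$.

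\medskip\noindent\textbf{Pairs of pants.}
A pair of pants with labels $1,2,3$ is the double of a conformal hexagon along three alternate sides, the \emph{seams}. The moduli space of hexagons compactifies to the three-dimensional associahedron. Its nine faces correspond to the pairs of non-adjacent sides, and near such a face the two sides bound a long strip. We remove the three closed faces for which neither side is a seam, and call the result $\PP$. It has two kinds of faces.
\begin{itemize}
\item On $\partial_i\PP$ the $i$-th circle has \emph{shrunk}. This face belongs to the two seams adjacent to that circle. A disc splits off at an interior node, and on the remaining surface an interior marked point replaces the circle. The three faces $\partial_i\PP$ meet in one point, the sphere with three marked points.
\item On $\partial_k'\PP$ the $k$-th circle is \emph{pinched}. This face belongs to the $k$-th side and the opposite seam. If $\{i,k,l\}=\{1,2,3\}$, it is the product of the families of annuli for $(k,i)$ and $(k,l)$, joined at their points $(0,0)$. The faces $\partial'_k\PP$ are pairwise disjoint, and $\partial_k'\PP\cap\partial_k\PP=\emptyset$.
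\end{itemize}
On the side of the hexagon that doubles to the $k$-th circle we choose a marked point, depending smoothly on the parameter. Near $\partial_k'\PP$ we place it in the middle of the long strip. Near the other two pinched faces we take the point $(r,0)$ of the relevant annulus. Since the side is an interval, these choices extend over $\PP$.

We choose data that are consistent in the sense of \cite[Section (9i)]{Se}. On $\partial_k'\PP$ they are the data of the two annuli. On $\partial_i\PP$ they equal $(J_i,0)$ near the $i$-th marked point. Near each face they are obtained by gluing. Such data are constructed by induction over the strata, since the conditions on $s$, and then those on $\nu$, are convex.

\subsection{The counts}\label{subsec:counts}

Suppose that we are given a family of domains with data, and cells in which the marked points are required to lie. The \emph{count} is the sum of the signed weights of those solutions whose moduli space has expected dimension zero. It is extended linearly in the cells.

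We also allow auxiliary parameters, ranging over a compact manifold with corners, on which the data and the constraints depend. In particular, the $n$ real conditions that define $\pp$, one for each factor, may be imposed at $n$ points of a boundary circle that move with these parameters.

\begin{prop}[Boundary formula]\label{prop:bdry}
For generic inhomogeneous terms each count is an element of $\Lambda$ of order at least $-\eps$. The signed weights of the ends of the one-dimensional moduli spaces add up to zero. These ends are the following.
\begin{enumerate}[(a)]
\item An auxiliary parameter reaches the boundary of its range, or a constrained point reaches the boundary of its cell.
\item One of the discs $\phi_i(D_j^\pm)$ bubbles off at a boundary marked point, and one real condition in the $j$-th factor is lost. The two discs together contribute $W_{ij}$ times the count without that condition.
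\item The $i$-th circle shrinks. Its constraint $\alpha$ is replaced by $o(\alpha)$.
\item The $k$-th circle is pinched. Its constraint $\alpha$ is replaced by $\Delta(\alpha)$, imposed on the two points $(0,0)$.
\end{enumerate}
The signs follow the Koszul rule.
\end{prop}

This is proved in Appendix \ref{sec:aux}. We define linear maps
\[
F_{ki}:K_k\ox B_i\to\Lambda,\qquad N_k:E_k\ox B_i\ox B_l\to\Lambda,\qquad\Phi:B_1\ox B_2\ox B_3\to\Lambda
\]
by counting annuli, pairs of annuli, and pairs of pants, respectively. An input $\widehat\alpha\in\widehat K_i$ means that the $i$-th circle is present and that its marked point lies in $\alpha$. An input in $X_i$ means that we count over the stratum where this circle has shrunk, and constrain the interior marked point. Ends of types (a), (b), and (c) make up the differentials of our complexes. Hence
\begin{equation}\label{eq:cocycles}
F_{ki}\circ d=0,\qquad N_k\circ d=0,\qquad\Phi\circ d=\sum_k\pm N_k\circ(\Delta\pi_k\ox\id\ox\id).
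\end{equation}
Here and below tensor factors are reordered as needed. For constraints in $K_k\ox K_k\subset E_k$ the moduli spaces are products, so on this subcomplex
\begin{equation}\label{eq:product}
N_k=\pm F_{ki}\ox F_{kl}.
\end{equation}

We now modify $F_{ki}$ so that its restriction to $K_k\ox X_i$ becomes effective. On $\Sigma_\infty$ we choose a generic path of data with rotation-invariant $J$, parametrized by $\ell\in[0,1]$. It starts at the given data and ends with $J\equiv J_k$. By Gromov compactness, for $J\equiv J_k$ and $\nu$ in some $C^\infty$-neighbourhood of zero, every solution has effective weight. We take this neighbourhood convex and rotation-invariant, and let the path end in it.

Let $P:K_k\ox X_i\to\Lambda$ be the count at $\ell=1$, and $H$ the count with $\ell$ free. We orient the path so that $H\circ d=P-F_{ki}$ on $K_k\ox X_i$. We extend $H$ by zero on $K_k\ox\widehat K_i$ and define
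\[
G_{ki}:=F_{ki}+H\circ d.
\]
Then
\begin{equation}\label{eq:G}
G_{ki}\circ d=0,\qquad G_{ki}|_{K_k\ox X_i}=P,\qquad
G_{ki}(\beta\ox\widehat\alpha)=F_{ki}(\beta\ox\widehat\alpha)\pm H(\beta\ox o(\alpha)).
\end{equation}
On basis elements $P$ is effective, and neither $P$ nor $H$ involves the variables $z_i,w_{ij}$.

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main} (Three tori)}\label{subsec:main}

We write $\eta:=(p+tS)^{\ox m}$ for the indicated cycle in the factors $j\geq1$, and define elements of $B_i$ by
\[
x_i:=\widehat\pp,\qquad y_i:=\widehat\cc_0-D^+\ox\eta,\qquad b_i:=\big(p+(q/z_i)S\big)\ox\eta.
\]
If $w_{ij}=1$ for all $j\geq1$, then $o(\cc_0)=c\ox\eta$ and $o(\pp)=b_i+W_iD^+\ox\eta$. In that case
\begin{equation}\label{eq:xyb}
dy_i=0,\qquad db_i=0,\qquad dx_i=b_i-W_iy_i.
\end{equation}
For $k\neq i$ and $I\subset\{0,\dots,m\}$ we define
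\[
g_{ki}^I:=\overline{G_{ki}(\alpha_I\ox y_i)}.
\]
These elements have order at least $-\eps$. The theorem rests on two results about them, whose proofs are given afterwards.

\begin{prop}[Pairs of pants]\label{prop:pants}
There exists $\Xi\in\Lambda$ with $\ord\Xi\geq-2\eps$ such that
\begin{equation}\label{eq:pants}
4^mt^{2m}\Big(q+q^2\sum_{i<l}\frac1{z_iz_l}\Big)
=W_1W_2W_3\,\Xi+\sum_k\sum_I\pm W_iW_l\,g_{ki}^I\,g_{kl}^I\prod_{j\in I}\overline{\lambda_{kj}^-}.
\end{equation}
In the last sum $i$ and $l$ are the two indices different from $k$.
\end{prop}

\begin{prop}[Annuli]\label{prop:ann}
Every monomial of $g_{ki}^I$ of area less than $\kappa$ satisfies either $\sigma>0$, or $\sigma=0$ and $e\geq1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the three tori are pairwise disjoint. The monomial $qt^{2m}$ occurs on the left of \eqref{eq:pants}. It has area $1+2ma$, $\sigma=2$, and $e=1$. We show that it does not occur on the right.

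By \eqref{eq:eps}, the first term on the right has order at least $3A-2\eps>1+2ma$. Hence $qt^{2m}$ must be a product of monomials taken from $W_i$, $W_l$, $g_{ki}^I$, $g_{kl}^I$, and a product of disc weights. Each of the two monomials taken from $g_{ki}^I$ and $g_{kl}^I$ then has area at most
\[
1+2ma-2A+\eps<\kappa.
\]
So Proposition \ref{prop:ann} applies to both. The monomials of $W_i$ and $W_l$ have $\sigma=1$, and all other factors have $\sigma\geq0$. Therefore the two monomials in question have $\sigma=0$, and thus $e\geq1$. By \eqref{eq:eff} the whole product has $e\geq2$. This contradiction proves Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pants}]
We set all $w_{ij}$ equal to $1$. Let $Y_i\subset B_i$ be the subcomplex with basis $x_i,y_i,b_i$. Consider the cocycle
\[
\Psi_k:=N_k\circ(\Delta\ox\id\ox\id):K_k\ox Y_i\ox Y_l\to\Lambda.
\]
We change it three times by a coboundary.

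\textbf{First}, $E_{kj}$ is the direct sum of $K_{kj}\ox K_{kj}$ and the contractible complex spanned by $\tau^+$ and $d\tau^+$. The projection and the contraction have integer coefficients. Hence $\Delta$ is homotopic to a chain map $\Delta':K_k\to K_k\ox K_k$. In one factor $\Delta'(p)=p\ox p+\lambda_{kj}^-\,c\ox c$, so
\begin{equation}\label{eq:Delta'}
\Delta'(\pp)=\sum_I\pm\Big(\prod_{j\in I}\lambda_{kj}^-\Big)\,\alpha_I\ox\alpha_I.
\end{equation}
We replace $\Delta$ by $\Delta'$. By \eqref{eq:product}, $N_k$ then becomes $\pm F_{ki}\ox F_{kl}$.

\textbf{Second}, we replace $F_{ki}$ and $F_{kl}$ by the cohomologous cocycles $G_{ki}$ and $G_{kl}$.

\textbf{Third}, we precompose with the chain map $\rho:Y_i\to Y_i$ given by
\[
\rho(x_i)=0,\qquad\rho(y_i)=y_i,\qquad\rho(b_i)=W_iy_i,
\]
and likewise for $Y_l$. By \eqref{eq:xyb}, the map that sends $b_i$ to $x_i$ and kills $x_i,y_i$ is a homotopy between $\rho$ and the identity.

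Call the result $\Psi_k'$. We have $\Psi_k'-\Psi_k=T_k\circ d$. The values of $T_k$ on basis elements involve at most two counts and otherwise only disc weights, so they have order at least $-2\eps$. By \eqref{eq:cocycles}, for suitable signs the map $\Phi':=\Phi+\sum_k\pm T_k\circ\pi_k$ on $Y_1\ox Y_2\ox Y_3$ satisfies
\begin{equation}\label{eq:Phi'}
\Phi'\circ d=\sum_k\pm\Psi_k'\circ\pi_k.
\end{equation}
Here $\pi_k$ acts on the $k$-th factor. We evaluate this identity on
\[
\xi:=x_1\ox b_2\ox b_3+W_1\,y_1\ox x_2\ox b_3+W_1W_2\,y_1\ox y_2\ox x_3.
\]
By \eqref{eq:xyb},
\[
d\xi=b_1\ox b_2\ox b_3-W_1W_2W_3\,y_1\ox y_2\ox y_3.
\]
Since $\pi_k(b_k)=0$, we have $\Phi'(b_1\ox b_2\ox b_3)=\Phi(b_1\ox b_2\ox b_3)$. By Lemma \ref{le:spheres} below this is the left side of \eqref{eq:pants}. We put $\Xi:=\Phi'(y_1\ox y_2\ox y_3)$.

Since $\rho(x_i)=0$, the map $\Psi_k'\circ\pi_k$ kills all summands of $\xi$ except the one that contains $x_k$. By \eqref{eq:Delta'}, its value on that summand is the $k$-th term of the last sum in \eqref{eq:pants}. This proves Proposition \ref{prop:pants}.
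\end{proof}

For Proposition \ref{prop:ann} we exploit the rotational symmetry of the annulus. We fix $k\neq i$ and write $G:=G_{ki}$. We call an element of $\Lambda$ \emph{negligible} iff it has the form
\[
R+\sum_jW_{kj}R_j+\sum_jW_{ij}R_j',\qquad R\text{ effective},\quad\ord R_j,\ \ord R_j'\geq-\eps.
\]

\begin{lem}[Rotation]\label{le:rot}
For suitable signs the following element is negligible:
\[
\sum_j\pm\nabla_{kj}G(\cc_j\ox\widehat\pp)+\sum_j\pm\nabla_{ij}G(\pp\ox\widehat\cc_j).
\]
\end{lem}

\begin{proof}
We concatenate the parameter intervals $r\in(0,\infty]$ and $\ell\in[0,1]$. For a point $\theta=(\theta_{kj},\theta_{ij})_j$ of the torus $(\R/\Z)^{2n}$ we impose the conditions
\[
\big(\phi_k^{-1}u(0,\theta_{kj})\big)_j=p_j,\qquad\big(\phi_i^{-1}u(r,\theta_{ij})\big)_j=p_j\qquad(j=0,\dots,m).
\]
The subscript $j$ denotes the component in $S_j$. On the $\ell$-interval we replace the second group of conditions by the constraint $o(\pp)$ at $\infty$. For a piecewise linear $1$-cycle $\Gamma$ in $(\R/\Z)^{2n}$, let $Z(\Gamma)$ be the count in which $\theta$ ranges over $\Gamma$.

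\begin{claim}\label{cl:1}
If $\Gamma$ is null-homologous then $Z(\Gamma)$ is negligible.
\end{claim}

We let $\theta$ range over a $2$-chain bounded by $\Gamma$ and apply Proposition \ref{prop:bdry}. The boundary of the chain contributes $Z(\Gamma)$. The ends at $r=\infty$ cancel those at $\ell=0$, and the ends at $\ell=1$ contribute an effective element. Disc bubbles contribute multiples of the $W_{kj}$ and $W_{ij}$. So does the boundary of the interior constraint, since $d\,o(\pp)=\sum_jW_{ij}\,o(\cc_j)$. This proves Claim \ref{cl:1}.

\begin{claim}\label{cl:2}
If $\Gamma$ is the diagonal circle then $Z(\Gamma)$ is negligible.
\end{claim}

Let $\theta=(\vartheta,\dots,\vartheta)$. Rotating the domain by $\vartheta$ moves all boundary conditions to the angle $0$. This preserves $J$ and the point $\infty$, and rotates $\nu$. Hence $Z(\Gamma)$ is the count for $\theta=0$ and a loop of inhomogeneous terms. Our conditions on these terms are convex, so the loop bounds a generic disc of terms satisfying the same conditions. We apply Proposition \ref{prop:bdry} with this disc as auxiliary parameter space. Its boundary contributes $Z(\Gamma)$, and the other ends are as in Claim \ref{cl:1}. This proves Claim \ref{cl:2}.

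\begin{claim}\label{cl:3}
For the coordinate circles through $0$ in the directions $\theta_{kj}$ and $\theta_{ij}$, the count $Z$ equals $\pm\nabla_{kj}G(\cc_j\ox\widehat\pp)$ and $\pm\nabla_{ij}G(\pp\ox\widehat\cc_j)$, respectively.
\end{claim}

Consider the first circle and omit the condition at the moving point. By \eqref{eq:G}, the remaining conditions define the isolated solutions counted by $G(\cc_j\ox\widehat\pp)$. For each of them, the signed number of angles at which the omitted condition holds is the winding number $\gamma_{kj}$, up to an overall sign. The operator $\nabla_{kj}$ multiplies the weight by this number.

For the second circle the same argument applies on the $r$-interval and gives $\pm\nabla_{ij}F_{ki}(\pp\ox\widehat\cc_j)$. On the $\ell$-interval no condition involves $\theta_{ij}$, so there are no isolated solutions. On the other hand $\nabla_{ij}H(\pp\ox o(\cc_j))=0$, because $\nabla_{ij}$ kills the coefficients of $o(\cc_j)$ and the values of $H$ on basis elements. This proves Claim \ref{cl:3}.

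The diagonal circle is homologous to the sum of the $2n$ coordinate circles. Lemma \ref{le:rot} therefore follows from the three claims.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ann}]
\textbf{Assume first that $I\neq\emptyset$.} We set the $w_{ij}$ equal to $1$, keep the $w_{kj}$ as variables, and define $g(\alpha):=G(\alpha\ox y_i)$. Then $g\circ d=0$.

Suppose that $I$ contains some $j\geq1$. We apply $\nabla_{kj}$ to the equation $g(d\alpha_{I\setminus\{j\}})=0$ and then set all $w$-variables equal to $1$. By \eqref{eq:crit}, $2t\,g_{ki}^I$ is $W_k$ times an element of order at least $-\eps$. Hence $\ord g_{ki}^I\geq\kappa$. If $I=\{0\}$, then $g(d\pp)=0$ gives $W_kg_{ki}^I=0$, so $g_{ki}^I=0$. In both cases there is no monomial of area less than $\kappa$.

\textbf{Assume now that $I=\emptyset$.} We abbreviate
\[
U:=\overline{G(\cc_0\ox\widehat\pp)},\qquad V:=g_{ki}^\emptyset.
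\]
The equation $G(d(\pp\ox x_i))=0$ and \eqref{eq:xyb} give
\begin{equation}\label{eq:first}
W_kU-W_iV=-\overline{P(\pp\ox b_i)}.
\end{equation}
The right side is effective and contains no positive power of $z_i$.

\begin{claim}\label{cl:4}
For one choice of sign,
\begin{equation}\label{eq:second}
\ord\big(\nabla_{k0}U\pm\nabla_{i0}V\big)\geq\kappa.
\end{equation}
\end{claim}

With all variables present, $G(d(\pp\ox\widehat\pp))=0$ reads
\[
\sum_jW_{kj}\,G(\cc_j\ox\widehat\pp)-\sum_jW_{ij}\,G(\pp\ox\widehat\cc_j)=-P(\pp\ox o(\pp)).
\]
Let $j\geq1$. We apply $\nabla_{kj}^2$ and set all $w$-variables equal to $1$. By \eqref{eq:crit}, the element $4t\,\overline{\nabla_{kj}G(\cc_j\ox\widehat\pp)}$ is effective up to terms of area at least $A-\eps$. After this substitution, an effective monomial of area less than $A$ is a power of $t$. Hence $\overline{\nabla_{kj}G(\cc_j\ox\widehat\pp)}$ is a Laurent polynomial in $t$, up to terms of area at least $\kappa$.

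The same holds for $\overline{\nabla_{ij}G(\pp\ox\widehat\cc_j)}$, and for $\overline f$ whenever $f$ is negligible. By Lemma \ref{le:rot} it therefore holds for
\[
\nabla_{k0}U\pm\nabla_{i0}\overline{G(\pp\ox\widehat\cc_0)}.
\]
Every monomial of this expression involves $z_k$ or $z_i$, so the Laurent polynomial vanishes. Finally, $V$ differs from $\overline{G(\pp\ox\widehat\cc_0)}$ by $\overline{P(\pp\ox D^+\ox\eta)}$, which is independent of $z_i$. This proves Claim \ref{cl:4}.

The annuli counted by $U$ and $V$ have one modulus and satisfy $2n-1$ conditions, so their Maslov index is $2m$. The index formula gives the same degree for the terms that come from $H$ and $P$. Thus all monomials of $U$ and $V$ have degree $m$. Such a monomial has
\begin{equation}\label{eq:area}
\area=ma+(A-a)\sigma+(1-2A)e.
\end{equation}
Let $U_{\sigma,e}$ and $V_{\sigma,e}$ be the parts of $U$ and $V$ with given values of $\sigma$ and $e$. Their area is fixed, so they are finite sums. As Laurent polynomials in $z_k,z_i$ they are homogeneous of degree $\sigma-2e$. If $\sigma,e\leq0$ and $(\sigma,e)\neq(0,0)$, then \eqref{eq:area} is less than $-\eps$, by \eqref{eq:eps} and $ma<\kappa$. Hence
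\begin{equation}\label{eq:start}
U_{\sigma,e}=V_{\sigma,e}=0\qquad\text{if }\sigma,e\leq0,\ (\sigma,e)\neq(0,0).
\end{equation}

\begin{claim}\label{cl:5}
Let $f,f'$ be Laurent polynomials in $z_k,z_i$, homogeneous of the same non-positive degree. If $z_kf=z_if'$ and $\nabla_{k0}f\pm\nabla_{i0}f'=0$, then $f=f'=0$.
\end{claim}

We write $f=z_ih$ and $f'=z_kh$. Then $\partial h/\partial z_k\pm\partial h/\partial z_i=0$. If $h$ had a pole in one variable, differentiation in that variable would raise its order, and the other derivative could not cancel it. So $h$ is a polynomial. Since it is homogeneous of negative degree, it vanishes. This proves Claim \ref{cl:5}.

\textbf{Let $\sigma<0$.} We show by induction on $e$ that $U_{\sigma,e}=V_{\sigma,e}=0$ as long as \eqref{eq:area} is less than $\kappa$. By \eqref{eq:start} we may assume that $e\geq1$. Consider the part of \eqref{eq:first} with values $(\sigma+1,e)$. It has area less than $\kappa+A<1$. Since $e>\sigma+1$, its right side vanishes by \eqref{eq:eff}. Hence
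\[
z_kU_{\sigma,e}-z_iV_{\sigma,e}=\frac q{z_k}U_{\sigma,e-1}-\frac q{z_i}V_{\sigma,e-1}=0.
\]
Now \eqref{eq:second} and Claim \ref{cl:5} complete the induction step.

\textbf{Let $\sigma=0$.} By \eqref{eq:start} it remains to show that $V_{0,0}=0$. The part of the right side of \eqref{eq:first} with values $(1,0)$ is effective and has no positive power of $z_i$. It therefore equals $\beta z_kt^m$ for some rational number $\beta$. Using \eqref{eq:start} we obtain
\[
z_k(U_{0,0}-\beta t^m)=z_iV_{0,0}.
\]
Since $ma<\kappa$, we may use \eqref{eq:second} and apply Claim \ref{cl:5} to $U_{0,0}-\beta t^m$ and $V_{0,0}$. Thus $V_{0,0}=0$. This proves Proposition \ref{prop:ann}.
\end{proof}

\subsection{Proofs of Corollaries \ref{cor:link} (Non-displaceable link) and \ref{cor:rec} (Recurrence)}

\begin{proof}[Proof of Corollary \ref{cor:link}]
We apply Theorem \ref{thm:main} to $L$, $L'$, and the given image of $L$.
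\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rec}]
Let $T$ be the set of $k\in\N$ with $\phi^k(L)\cap L=\emptyset$. If $k,l\in T$, then $\phi^k(L)$ is disjoint from $L$ and from $\phi^{k+l}(L)$. Theorem \ref{thm:main} implies that $k+l\notin T$. So $T$ is empty or disjoint from one of its translates. Its upper density is therefore at most $\frac12$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flex} (Displaceable link)}

\begin{proof}
Let $h:S_0\to[-\frac14,\frac14]$ be the Hamiltonian of mean zero whose flow $R_s$ is a rotation about a horizontal axis, with $R_1$ the half-turn. We write $C:=C_0$ and $C':=R_1(C)$. For $j\geq1$ we use action-angle coordinates $(\theta_j,\xi_j)\in\R/\Z\times(-a,a)$ on $S_j$ minus its poles, so that $C_j=\{\xi_j=0\}$.

Let $I_1:=[0,\frac14]$ and $I_0:=[\frac12,\frac34]$. We choose smooth functions $\psi,\chi_0,\chi_1$ on $\R/\Z$ such that for $\iota=0,1$,
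\[
\psi=\iota\text{ on }I_\iota,\qquad|\psi'|\leq5,\qquad\chi_\iota'=\frac1m\text{ outside }I_\iota,\qquad|\chi_\iota'|\leq\frac4m.
\]
On $(\R/\Z)^m$ we define
\[
s(\theta):=\frac1m\sum_j\psi(\theta_j),\qquad f_\iota(\theta):=\sum_j\chi_\iota(\theta_j).
\]
Consider the four tori
\begin{align*}
T_1&:=\big\{(x,\theta,df_1-df_0)\,\big|\,x\in C\big\},&
T_3&:=\big\{(R_{s(\theta)}x,\theta,-df_1-df_0+h(x)\,ds)\,\big|\,x\in C\big\},\\
T_2&:=\big\{(x,\theta,df_0-df_1)\,\big|\,x\in C'\big\},&
T_4&:=\big\{(R_{s(\theta)}x,\theta,df_1+df_0+h(x)\,ds)\,\big|\,x\in C'\big\}.
\end{align*}
The set $T_1\cup T_2$ is obtained from $L\cup L'$ by a Hamiltonian that depends only on $\theta$ for $x$ near $C$, and likewise for $x$ near $C'$. The set $T_3\cup T_4$ is obtained by another such Hamiltonian, followed by the time-one map of $s(\theta)h(x)$. Along these isotopies
\[
|\xi_j|\leq\frac8m+\frac5{4m}<a.
\]
So the Hamiltonians can be cut off near the poles, and both sets are Hamiltonian images of $L\cup L'$ in $M$.

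At a point of $T_1\cap T_3$ or $T_2\cap T_4$ we have $2|\chi_1'(\theta_j)|\leq5/(4m)$ for every $j$. Hence all $\theta_j$ lie in $I_1$, and $s(\theta)=1$. This is impossible, since $R_1$ exchanges the disjoint circles $C$ and $C'$. At a point of $T_2\cap T_3$ or $T_1\cap T_4$ the same inequality holds for $\chi_0$. Then $s(\theta)=0$, which is impossible as well. Thus $T_1\cup T_2$ and $T_3\cup T_4$ are disjoint. This proves Theorem \ref{thm:flex}.
\end{proof}

\appendix
\section{Auxiliary results}\label{sec:aux}

\subsection{Compactness, gluing, and orientations}

Near the boundary and near the nodes of our domains the equation is the unperturbed Cauchy--Riemann equation. We use the following standard results.
\begin{itemize}
\item \emph{Compactness} \cite{IS,McS}. A sequence of solutions with bounded energy and convergent, possibly degenerating, domains has a subsequence that converges to a solution on the limit domain together with trees of holomorphic spheres and discs. The components connect at the nodes, and the homology class is eventually constant and equal to that of the limit.
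\item \emph{Gluing} (\cite[Chapter 10]{McS} for interior nodes; \cite[Section 4]{BC} and \cite[Chapter 7]{FOOO} for boundary nodes). Near a rigid, transversally cut out nodal solution, the compactified moduli space is parametrized by the gluing parameters of the domain.
\item \emph{Orientations} (\cite{Cho}, \cite[Chapter 8]{FOOO}, \cite{WW}). Trivializations of the $TL_i$ orient the determinant lines. These orientations are compatible with direct sums and gluing, up to the Koszul rule and signs that do not depend on the homology classes.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:bdry}]
\textbf{The removed faces.} Near a face that was removed from $\PP$, and for $r\to0$, the domain contains a conformal rectangle $[0,T]\times[0,1]$ with $T\to\infty$, whose long sides have different labels. Since the tori are disjoint, each segment $\{\text{pt}\}\times[0,1]$ is mapped to a path whose length is bounded below. The bound is uniform, because the $J^s$ form a compact family. By the Cauchy--Schwarz inequality the energy is at least a positive multiple of $T$. In view of \eqref{eq:energy}, solutions of bounded area therefore lie over a compact set of parameters. By compactness they represent finitely many classes. By \eqref{eq:energy} their area exceeds $-\eps$.

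\textbf{Transversality.} We call the components of a domain that carry data \emph{principal}. On each of them, $\nu$ can be varied freely over some open set. A distribution that annihilates the image of the universal linearized operator, restricted to sections vanishing at finitely many given points, vanishes on this open set. By unique continuation it vanishes away from those points, and being of class $L^{p'}$ for the $W^{1,p}$ setting, it vanishes identically. So the universal moduli space is a manifold, and evaluation at finitely many distinct points is a submersion. If moving points coincide, the conditions at them concern different factors and are still independent.

By the Sard--Smale theorem, for generic $\nu$ all our moduli spaces are manifolds of the expected dimension. This includes the countably many spaces with weakened constraints that appear below. In particular, those of negative expected dimension are empty.

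\textbf{Limits.} Consider a limit of solutions in a moduli space of dimension at most one. Each tree of non-principal components is holomorphic for a single structure $J^s$, which is $J_i$ if the tree has boundary on $L_i$. Since $J^s$ is isomorphic to $J^0$, the tree splits into $n$ curves in the spheres $S_j$. The $j$-th of them has Maslov index $0$ if it is constant, $2$ if its only non-constant component is one of the discs $D_j^\pm$, and at least $4$ otherwise.

In factors in which the tree is constant, the constraints pass to the principal part. In the other factors some conditions may be lost. We call the Maslov index of a tree, minus the number of lost conditions, its \emph{defect}. At a shrunk or pinched circle we count lost conditions relative to the configuration with a constant disc. For that configuration the index and the number of conditions both exceed the original ones by $n$. Hence the dimension of the moduli space of the principal part is the original dimension, minus the codimension of the parameter stratum, minus the sum of the defects. There are five kinds of trees.
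\begin{enumerate}[(i)]
\item A tree that is not attached at a marked point or a node loses no condition. Its defect is at least $2$.
\item A tree at an interior marked point consists of spheres. Suppose that it is non-constant in $f$ factors. Then its Maslov index is at least $4f$, and the marked point lies in the image of a smooth map from the product of the given cell with $(S^2)^f$. Its defect is at least $2$.
\item A tree at a boundary marked point loses at most one condition in each non-constant factor. Its defect is at least $1$, with equality exactly in case (b).
\item Consider a shrunk circle with constraint $\alpha$. In a factor where $\alpha$ is $c$, at most one condition can be lost. In a factor where $\alpha$ is $p$, at most two can be lost. So the defect is non-negative. It vanishes only if the tree is a single disc that is constant in the former factors, and constant or equal to $D_j^\pm$ in each of the latter. A biholomorphism onto $D_j^\pm$ that sends the marked point to $p_j$ is determined by its value at the node, which ranges over the interior of $D_j^\pm$. These are the cells and weights of $o(\alpha)$. The description does not change if the factors have separate marked points.
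\item Consider a pinched circle. The tree joins the two points $(0,0)$ and carries the marked point. A constant factor gives the constraint $p\ox p$ or $\delta$, of codimension two or one. As in (iv), the defect is non-negative. It vanishes only for a single disc with three special points that is constant where $\alpha$ is $c$, and constant or equal to $D_j^\pm$ where $\alpha$ is $p$. In the non-constant case the disc is determined by its values at the two nodes, which range over the interior of $\tau^\pm$. These are the cells and weights of $\Delta(\alpha)$.
\end{enumerate}
It follows that the zero-dimensional moduli spaces are compact, and that the one-dimensional ones have only the limits listed in the proposition.

\textbf{Gluing.} The discs that occur are regular, being products of constant discs and the $D_j^\pm$. The principal parts are transverse to the cells that these discs sweep out. In cases (b) and (c) the family has one real gluing parameter. In case (d) there are two nodes, whose gluing parameters agree because the marked point lies in the middle of the strip. So each configuration is the limit of exactly one end.

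\textbf{Signs.} We trivialize $TL_i$ by the product structure. The Cauchy--Riemann operator of each disc above is a direct sum over the factors. Hence the signs in (b), (c), and (d) are determined, through the Koszul rule, by the case of one factor.

In that case the biholomorphisms onto $D^\pm$ that send $1$ to $p$ form a copy of $D^\pm$. The two bundle pairs are isomorphic, so either both copies carry the complex orientation or both carry the opposite one, depending on conventions. Multiplying the sign of every solution by $(-1)^{\deg}$ passes from one alternative to the other. It does not affect closed curves, whose degree is even. We use the first alternative, which gives the formula for $o$. The boundary of $D^\pm$ is the stratum on which a disc has bubbled off at the marked point, and $\partial D^\pm=\pm c$. This gives the coefficient $\lambda^+-\lambda^-$ in (b). Likewise the three sides of $\tau^\pm$ are the three ways in which such a bubble occurs on a disc with three marked points. This fixes the signs in $\Delta$ as those for which it is a chain map. This proves Proposition \ref{prop:bdry}.
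\end{proof}

\subsection{The count of spheres}

The last lemma was used in the proof of Proposition \ref{prop:pants}.

\begin{lem}\label{le:spheres}
We have
\[
\Phi(b_1\ox b_2\ox b_3)=4^mt^{2m}\Big(q+q^2\sum_{i<l}\frac1{z_iz_l}\Big).
\]
\end{lem}

\begin{proof}
The domain is the sphere with three marked points. Each $b_i$ is a linear combination of closed submanifolds, namely images under $\phi_i$ of products of points and spheres. We deform the data to $(J^0,0)$. At the same time we isotope the three constraints to product submanifolds whose base points are distinct in every factor. The resulting problem is a product of transversally cut out problems for rational maps. By Proposition \ref{prop:bdry}, a generic such deformation does not change the count.

In one factor there are two kinds of isolated solutions, both with positive sign. If all three constraints are points, there is one map of degree one. If exactly one is a point, there is one constant map. Thus the factor $j=0$ contributes $q+\sum_{i<l}(q/z_i)(q/z_l)$, and each other factor contributes $t^2+3t^2$. This proves Lemma \ref{le:spheres}.
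\end{proof}

\begin{thebibliography}{FOOO2}

\bibitem[Ab]{Ab} M.~Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. IH\'ES 112 (2010).

\bibitem[BC]{BC} P.~Biran, O.~Cornea, \emph{Quantum structures for Lagrangian submanifolds}, arXiv:0708.4221.

\bibitem[BS]{BS} F.~Bro\'ci\'c, E.~Shelukhin, \emph{A counterexample to Lagrangian Poincar\'e recurrence}, arXiv:2409.14225.

\bibitem[CS]{CS} Yu.~Chekanov, F.~Schlenk, \emph{Lagrangian product tori in symplectic manifolds}, Comment. Math. Helv. 91 (2016).

\bibitem[Cho]{Cho} C.-H.~Cho, \emph{Holomorphic discs, spin structures, and Floer cohomology of the Clifford torus}, Int. Math. Res. Not. (2004).

\bibitem[CO]{CO} C.-H.~Cho, Y.-G.~Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).

\bibitem[Fu]{Fu} K.~Fukaya, \emph{Counting pseudo-holomorphic discs in Calabi--Yau 3-fold}, Tohoku Math. J. 63 (2011).

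\bibitem[FOOO1]{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta, K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/International Press, 2009.

\bibitem[FOOO2]{FOOO2} K.~Fukaya, Y.-G.~Oh, H.~Ohta, K.~Ono, \emph{Lagrangian Floer theory and mirror symmetry on compact toric manifolds}, Ast\'erisque 376 (2016).

\bibitem[GG]{GG} V.~Ginzburg, B.~G\"urel, \emph{Hamiltonian pseudo-rotations of projective spaces}, Invent. Math. 214 (2018).

\bibitem[IS]{IS} S.~Ivashkovich, V.~Shevchishin, \emph{Gromov compactness theorem for $J$-complex curves with boundary}, Int. Math. Res. Not. (2000).

\bibitem[MSS]{MSS} C.~Y.~Mak, S.~Seyfaddini, I.~Smith, \emph{Orbifold Floer spectral invariants, symmetric product links and Weyl laws}, arXiv:2512.00454.

\bibitem[MS]{MS} C.~Y.~Mak, I.~Smith, \emph{Non-displaceable Lagrangian links in four-manifolds}, Geom. Funct. Anal. 31 (2021).

\bibitem[McS]{McS} D.~McDuff, D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., AMS, 2012.

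\bibitem[Po]{Po} L.~Polterovich, \emph{The geometry of the group of symplectic diffeomorphisms}, Birkh\"auser, 2001.

\bibitem[PS]{PS} L.~Polterovich, E.~Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. 159 (2023).

\bibitem[Se]{Se} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, EMS, 2008.

\bibitem[ST]{ST} J.~Solomon, S.~Tukachinsky, \emph{Relative quantum cohomology}, arXiv:1906.04795.

\bibitem[WW]{WW} K.~Wehrheim, C.~Woodward, \emph{Orientations for pseudoholomorphic quilts}, arXiv:1503.07803.

\end{thebibliography}
\end{document}
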